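# Semi-discrete optimal transport in polylogarithmically many Newton steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the quadratic optimal transport map from a log-concave density on $\mathbb R^d$ to an arbitrary measure on $N$ points can be found to accuracy $\varepsilon$ in $O(d^2\log^3(dN/\varepsilon))$ Newton steps. The bound does not depend on the positions or the masses of the points. In the plane, this gives an algorithm with running time nearly linear in $N$ and polylogarithmic in $1/\varepsilon$, for every density bounded above and below on a convex polygon. The best previous bounds at this accuracy were cubic or worse. The main tool is the log-concavity of Laguerre cell masses, which Benamou, Carlier, Mérigot and Oudet used to discretize Wasserstein gradient flows.

## 1. Introduction

### The problem

Let $y_1,\dots,y_N\in\mathbb R^d$ be distinct sites, with $N\ge2$. Let $\nu$ be a probability vector with positive entries, and let $\rho$ be a probability density with finite second moment. For weights $\psi=(\psi_i)$, put
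$$u_\psi(x)=\max_i\,(x\cdot y_i-\psi_i),\qquad T_\psi=\nabla u_\psi,\qquad G^\rho_i(\psi)=\rho\{T_\psi=y_i\}.$$
The regions where $T_\psi$ is constant form a *Laguerre (or power) diagram*. The optimal map from $\rho$ to $\sum_i\nu_i\delta_{y_i}$ for the cost $|x-y|^2$ is $T^*=T_{\psi^*}$, where $\psi^*\in\mathbb R^N$ solves $G^\rho(\psi^*)=\nu$ [3]. The problem is to solve this equation quickly.

By a *Newton step* we mean one linear solve in a weighted graph Laplacian, namely the Jacobian of the cell masses up to sign. A step also includes the construction of at most two diagrams, with their cell and facet masses.

### Best previous results

- Coordinate methods, which go back to Oliker and Prussner [15], have bounds of order $N^3/\varepsilon$ on the number of iterations; see [10].
- Kitagawa, Mérigot and Thibert [10], following Mirebeau [14], proved that a damped Newton method converges globally at a linear rate. They note that their bound on the damping parameter "degrades as $N$ grows to infinity". They leave its control for large $N$ open, calling this "plausible (but far from direct)" through regularity theory for the Monge–Ampère equation.
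- Agarwal, Raghvendra, Shirzadian and Yao obtained running time $N^{O(d)}\log(1/\varepsilon)$ [1], and then $O(N^4\log N\log(1/\varepsilon))$ in the plane [2]. Here $\varepsilon$ is the additive error in the cost, and the source is any compactly supported density given by a mass oracle.
- General cutting-plane methods [9] apply to the Kantorovich dual. Up to logarithmic factors, they use $N$ diagrams and $N^3$ further operations.
- Near-linear algorithms are known for approximating the cost within a factor $1+\varepsilon$, for example for norm costs in [1]. Their running time is polynomial in $1/\varepsilon$.

I know of no previous high-accuracy bound with a subpolynomial number of diagrams, or with subcubic running time, even for the uniform measure on a square.

### New results

Write $\|v\|_+=\sum_i\max(v_i,0)$. This quantity is monotone, subadditive and positively homogeneous. If $\sum_i v_i=0$, then $\|v\|_+=\|-v\|_+=\frac12\|v\|_1$.

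**Hypothesis (H).** The source $\sigma$ is a log-concave probability density on a convex body $\Omega$. A parallelepiped $Q\subset\Omega$ is given, with $|Q|\inf_\Omega\sigma\ge\beta>0$.

**Theorem 1.** Assume (H), let $0<\varepsilon\le\frac12$, and put $L=d\log(dN/\varepsilon)+\log(1/\beta)$. The algorithm of Section 4 returns $\psi$ with $\|\nu-G^\sigma(\psi)\|_+\le\varepsilon$ after
$$O\big(L^2\log(1/\varepsilon)\big)$$
Newton steps and $O(\log(1/\varepsilon))$ Legendre transforms (3). The implied constants are absolute.

If $\varepsilon\le\frac18\min_i\nu_i$, then $k$ further exact, undamped Newton steps reduce the error to at most $2^{-2^k}$.

For example, take equal masses and the uniform measure on a fixed convex body. Then $O(\log^3N+\log\log(1/\varepsilon))$ steps suffice, wherever the sites are.

**Corollary 2.** Let $\rho$ be any log-concave probability density on $\mathbb R^d$. Run on a suitable truncation of $\rho$, the algorithm finds $\psi$ with $\rho\{T_\psi\ne T^*\}\le\varepsilon$ in $O(d^2\log^3(dN/\varepsilon))$ Newton steps.

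For running times we use the real RAM model. The source need not be log-concave, or even continuous.

**Theorem 3.** Fix $d\ge2$, and assume the following.

- $\Omega$ is an intersection of $O(N)$ given half-spaces, and $[-1,1]^d\subset\Omega\subset\{|x|\le R\}$.
- The sites satisfy $1\le|y_i-y_j|\le\Delta$ for $i\neq j$.
- $\rho$ is a probability density on $\Omega$ with known bounds $0<\lambda\le\rho\le\kappa\lambda$, and the $\rho$-mass of a simplex is available at unit cost.

Then, for $0<\varepsilon\le\frac12$, a randomized algorithm computes $\psi$ with $\rho\{T_\psi\ne T^*\}\le\varepsilon$ in expected time
$$\kappa\,N^{\lceil d/2\rceil}\,\log^{O(1)}(NR\Delta\kappa/\varepsilon).$$

The normalizations involving $R$ and $\Delta$ are obtained by translating and dilating $\Omega$ and the sites separately. For bounded $\kappa$, the time is nearly linear in the plane. In every fixed dimension it is within logarithmic factors of the worst-case cost of constructing a single diagram.

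The guarantee implies the one in [1, 2]. Rerouting mass at most $\varepsilon$ turns $T_\psi$ into a plan with exact marginals. Its cost exceeds the optimum by at most $2\varepsilon\max_{x\in\Omega,\,i}|x-y_i|^2$.

### The idea

Benamou, Carlier, Mérigot and Oudet [6, §2] observed that the cell of a convex combination of weights contains the Minkowski combination of the cells. Each cell volume is therefore log-concave in the weights. They used this to discretize internal energies by convex functions.

We use it twice. First, log-concavity bounds every cell mass from above after a Newton step. Since total mass is conserved, this bounds the whole linearization error in $\ell^1$, with no geometric constant. (I believe an infinitesimal form of this combination appears in recent work on the stability of Brenier maps [16]. No result from there is used.)

An $\ell^1$ bound does not protect individual cells, and we do not try to protect them. Unlike the method of [10], ours lets cells vanish. The Minkowski inclusion then revives all of them at once, with polynomially small masses and at little cost to the others. Regrowing them takes polylogarithmically many steps, and the mass lost along the way is only a fraction of the previous error.

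## 2. The error of a Newton step

In Sections 2–4 we assume (H) and write $G=G^\sigma$. The density $\sigma$ is bounded, and it is continuous in the interior of $\Omega$.

We allow $\psi_i=+\infty$, which deletes site $i$. The *active set* $A=\{i:\psi_i<\infty\}$ is always nonempty. The closed cells
$$C_i(\psi)=\{x\in\Omega:\ x\cdot y_i-\psi_i=u_\psi(x)\}$$
cover $\Omega$ and overlap in null sets. Thus $G_i(\psi)=\sigma(C_i(\psi))$ and $\sum_iG_i(\psi)=1$.

**Lemma 4** (as in [6]). Let $\psi$ and $\varphi$ have the same active set, and let $0<\eta<1$. Then
$$C_i((1-\eta)\psi+\eta\varphi)\supset(1-\eta)C_i(\psi)+\eta\, C_i(\varphi),\tag{1}$$
$$G_i((1-\eta)\psi+\eta\varphi)\ge G_i(\psi)^{1-\eta}G_i(\varphi)^\eta.\tag{2}$$

*Proof.* The conditions $x\in\Omega$ and $x\cdot(y_j-y_i)\le\psi_j-\psi_i$ are jointly convex in $(x,\psi)$. This gives (1). The Prékopa–Leindler inequality states that $\sigma((1-\eta)X+\eta Y)\ge\sigma(X)^{1-\eta}\sigma(Y)^\eta$ for compact sets $X,Y$. This gives (2). ∎

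For distinct $i,j\in A$ and $h\in\mathbb R^A$, set
$$w_{ij}=\frac1{|y_i-y_j|}\int_{C_i(\psi)\cap C_j(\psi)}\sigma\,d\mathcal H^{d-1},\qquad (Jh)_i=\sum_{j\in A\setminus\{i\}}w_{ij}(h_j-h_i).$$
Vectors indexed by $A$ are extended by zero when needed. The next lemma is standard [10]. We include a proof to show that no general position assumption is needed.

**Lemma 5.** Suppose $G_i(\psi)>0$ for all $i\in A$. Then $\frac{d}{dr}G(\psi+rh)\big|_{r=0}=Jh$. The range of $J$ consists of all vectors in $\mathbb R^A$ with sum zero.

*Proof.* Fix $i\in A$. For $j\in A\setminus\{i\}$, let $H_j$ be the hyperplane where the affine functions of $i$ and $j$ agree. It separates two cells of positive mass, so it meets the interior of $\Omega$.

These hyperplanes are distinct. Indeed, suppose three of the affine functions agree on a hyperplane. Then one is a strict convex combination of the other two, so its cell is null.

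Write the indicator of $C_i(\psi+rh)$ as $1_\Omega$ times a product of indicators of half-spaces, and move the half-spaces one at a time. The $j$-th move contributes an integral over a slab along $H_j$, of signed width $r(h_j-h_i)/|y_j-y_i|$. Almost every point of $H_j$ lies neither on $\partial\Omega$ nor on another $H_k$. Dividing by $r$ and applying dominated convergence gives $w_{ij}(h_j-h_i)$.

The interior of $\Omega$ remains connected after removing finitely many affine subspaces of codimension two. Hence the graph $\{w_{ij}>0\}$ is connected. Its Laplacian is $-J$, which gives the statement about the range. ∎

**Lemma 6 (main estimate).** Let $m=G(\psi)$, with $m_i>0$ for all $i\in A$. Let $b=Jh$, and suppose $b_i\le m_i$ for all $i\in A$. Then
$$\|m+b-G(\psi+h)\|_+\le\sum_{i\in A}\frac{b_i^2}{m_i}.$$

*Proof.* By (2), the function $r\mapsto\log G_i(\psi+rh)$ is concave, with values in $[-\infty,0]$. Its derivative at $0$ is $b_i/m_i$. Since $e^x\le1+x+x^2$ for $x\le1$,
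$$G_i(\psi+h)\le m_ie^{b_i/m_i}\le m_i+b_i+b_i^2/m_i .$$
Thus $v=G(\psi+h)-m-b$ satisfies $\|v\|_+\le\sum_i b_i^2/m_i$. Its entries sum to zero, so $\|-v\|_+=\|v\|_+$. ∎

The estimate allows any change in the combinatorics of the diagram, including the disappearance of cells.

## 3. Starting and reviving cells

Write $Q=x_Q+Q_0$ with $Q_0=M[-1,1]^d$. Define
$$\psi_i^\circ=x_Q\cdot y_i+\frac1N\sum_{j=1}^N\|M^{\mathsf T}(y_i-y_j)\|_1,\qquad \alpha=\beta N^{-d}\le\tfrac12 .$$

**Lemma 7.** Every cell $C_i(\psi^\circ)$ contains a translate of $Q_0/N$. In particular, $G_i(\psi^\circ)\ge\alpha$.

*Proof.* The function $g(y)=\|M^{\mathsf T}y\|_1$ is the support function of $Q_0$. Hence $\partial g(y)\subset Q_0$ for all $y$, and $\partial g(0)=Q_0$.

Let $f(y)=x_Q\cdot y+\frac1N\sum_jg(y-y_j)$, so that $\psi_i^\circ=f(y_i)$. The set
$$\partial f(y_i)=x_Q+\frac1N\sum_j\partial g(y_i-y_j)$$
lies in $Q$. Because of the term $j=i$, it contains a translate of $Q_0/N$. The subgradient inequality shows that $\partial f(y_i)\subset C_i(\psi^\circ)$. ∎

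For any $\psi$, define finite weights by the Legendre transform
$$\bar\psi_i=\max_{x\in\Omega}\,(x\cdot y_i-u_\psi(x)),\qquad i=1,\dots,N.\tag{3}$$
We have $\bar\psi\le\psi$, and $x\cdot y_i-\bar\psi_i\le u_\psi(x)$ on $\Omega$. Therefore $u_{\bar\psi}=u_\psi$ on $\Omega$, and $G(\bar\psi)=G(\psi)$. Every $C_i(\bar\psi)$ is nonempty, since it contains a maximizer in (3).

**Lemma 8 (revival).** Let $\psi'=(1-\eta)\bar\psi+\eta\psi^\circ$ with $0<\eta<1$. Then
$$G_i(\psi')\ge\eta^d\alpha\quad\text{for all }i,\qquad \|G(\psi)-G(\psi')\|_+\le\eta\ln(1/\alpha).$$

*Proof.* By (1) and Lemma 7, the cell $C_i(\psi')$ contains a translate of $\eta Q_0/N$. This gives the first bound. By (2),
$$G_i(\psi')\ge G_i(\psi)^{1-\eta}\alpha^\eta\ge G_i(\psi)\big(1-\eta\ln(1/\alpha)\big).$$
Summing the losses over $i$ gives the second bound. ∎

## 4. The algorithm and the proof of Theorem 1

Set
$$a=\lceil\log_2(1/\alpha)\rceil,\qquad \eta=\frac\varepsilon{2a},\qquad \ell=\Big\lceil\log_2\frac1{\eta^d\alpha}\Big\rceil,\qquad t=\frac1{100\ell},\qquad K=200\ell^2,$$
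$$s_0=2^{-\ell},\qquad s_{k+1}=s_k+ts_k(1-s_k),\qquad \omega=\frac{t^2s_0\,\varepsilon}{2N}.$$
Then $\ell\ge3$, and the sequence $s_k$ increases within $(0,1)$. The inequality $\log_2a\le\log_2d+a/d$ gives
$$\ell\le1+2a+d\log_2(2d/\varepsilon)=O(L).$$

**Algorithm.** Start from $\psi=\psi^\circ$. Perform the following *phase* $\lceil\log_2(1/\varepsilon)\rceil$ times, and return $\bar\psi$.

1. *Revive.* Replace $\psi$ by $(1-\eta)\bar\psi+\eta\psi^\circ$.
2. For $k=0,\dots,K-1$, let $m=G(\psi)$ and $s=s_k$, and do the following.
   - *Clip the target.* Put $q_i=\min(\nu_i,m_i/s)$ and $p=q/\sum_iq_i$.
   - *Move.* Find $h\in\mathbb R^A$ with $\|Jh-ts(p-m)\|_\infty\le\omega/2$, and replace $\psi$ by $\psi+h$.
   - *Prune.* Simultaneously set $\psi_i=+\infty$ for all $i$ with $G_i(\psi)<\omega$.

Revival makes every mass at least $s_0\ge\omega$. Pruning leaves at least one site, because $N\omega<1$, and it can only enlarge the surviving cells. So at the start of every step, each active cell has mass at least $\omega$.

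We will show that $\sum_iq_i\ge\frac12$ throughout. Then $p$ is a probability vector supported on $A$, and $h$ exists by Lemma 5.

We track the *error* $E$ and the *clipped mass* $B$:
$$E=\|\nu-m\|_+,\qquad B=\|\nu-m/s\|_+=1-\sum_iq_i .$$

**Lemma 9.** Suppose a step starts with $B\le\frac12$ and $E\le\theta$, where $\theta\ge\varepsilon$. Put $\tau=ts$, and let primes denote values after the step, with $s'=s+\tau(1-s)$. Then
$$B'\le B+5t^2\theta,\qquad E'\le(1-\tau)E+\tau(B+5t\theta).$$

*Proof.* Since $B\le\frac12$, we have $q\le p\le2q\le2m/s$.

If $m_i\ge\nu_i$, then $q_i=\nu_i$. Otherwise $m_i\le q_i\le\nu_i$. In both cases $(\nu_i-m_i)_+=(\nu_i-q_i)+(q_i-m_i)_+$. Consequently
$$\|p-m\|_+\le\|p-q\|_++\|q-m\|_+=B+\|q-m\|_+=E .$$
Since $\sum_{i\in A}(p_i-m_i)=0$, it follows that
$$\sum_{i\in A}\frac{(p_i-m_i)^2}{m_i}=\sum_{i\in A}(p_i-m_i)\frac{p_i}{m_i}\le\frac{2E}s.\tag{4}$$

Write $b=Jh=\tau(p-m)+z$, with $\|z\|_\infty\le\omega/2$. On $A$ we have $b_i\le2tm_i+m_i/2\le m_i$, so Lemma 6 applies. By (4) and $m_i\ge\omega$,
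$$\|m+b-G(\psi+h)\|_+\le2\tau^2\,\frac{2E}s+2\sum_{i\in A}\frac{z_i^2}{m_i}\le4t^2s\theta+\frac{N\omega}2 .$$

Let $\tilde m=(1-\tau)m+\tau p=m+b-z$. The residual satisfies $\|-z\|_+\le N\omega/2$, and pruning gives $\|G(\psi+h)-m'\|_+\le N\omega$. Hence
$$\|\tilde m-m'\|_+\le4t^2s\theta+2N\omega\le5t^2s\theta.\tag{5}$$

From $m\ge sq$ and $p\ge q$ we get $\tilde m\ge((1-\tau)s+\tau)q=s'q$. Using (5) and $s'\ge s$,
$$B'=\|\nu-m'/s'\|_+\le\|\nu-q\|_++\frac{\|\tilde m-m'\|_+}{s'}\le B+5t^2\theta .$$

Finally,
$$\nu-m'=(1-\tau)(\nu-m)+\tau(\nu-p)+(\tilde m-m'),$$
and $\|\nu-p\|_+\le\|\nu-q\|_+=B$. Together with (5), this gives the bound on $E'$. ∎

**Lemma 10.** If a phase starts with error at most $\delta\in[\varepsilon,1]$, it ends with error at most $\delta/2$.

*Proof.* Put $\theta=2\delta$. Let $E_k$ and $B_k$ be the values after revival and $k$ steps.

By Lemma 8, $E_0\le\delta+\varepsilon/2\le\theta$. Also $B_0=0$, because every mass is at least $s_0$ and $\nu_i\le1$. We claim that for $0\le k\le K$,
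$$B_k\le5kt^2\theta,\qquad E_k\le\frac\theta8+\frac{7\theta}8\cdot\frac{1-s_k}{1-s_0}.\tag{6}$$

This holds for $k=0$. Suppose it holds for some $k<K$. Then $E_k\le\theta$ and $B_k\le5Kt^2\theta=\theta/10<\frac12$. So the step is well defined and Lemma 9 applies. Moreover,
$$B_k+5t\theta\le\Big(\frac1{10}+\frac1{60}\Big)\theta\le\frac\theta8,\qquad 1-s_{k+1}=(1-ts_k)(1-s_k).$$
These give (6) for $k+1$.

At each step the ratio $s_k/(1-s_k)$ is multiplied by $1+t/(1-ts_k)\ge1+t$. Since $(1+t)^{1/t}\ge2$ and $Kt=2\ell$,
$$\frac{s_K}{1-s_K}\ge2^{2\ell}s_0=2^\ell\ge8 .$$
Thus $1-s_K\le\frac19$, while $1-s_0\ge\frac78$. By (6), $E_K\le\theta/8+\theta/9\le\delta/2$. ∎

*Proof of Theorem 1.* The initial error is at most $1$. By Lemma 10, the final error is at most $\varepsilon$. The number of steps is $200\ell^2\lceil\log_2(1/\varepsilon)\rceil=O(L^2\log(1/\varepsilon))$.

For the last assertion, let $\nu_*=\min_i\nu_i$ and suppose $E\le\nu_*/8$. The vector $b=\nu-m$ satisfies $\|b\|_\infty\le E$ and $\|b\|_1=2E$. Hence $m_i\ge\nu_*/2\ge b_i$ for every $i$. Lemma 6, applied to the exact step $Jh=b$, gives $E'\le4E^2/\nu_*$.

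So $x=4E/\nu_*$ starts at most $\frac12$ and satisfies $x'\le x^2$. After $k$ steps, $E\le x\le 2^{-2^k}$. ∎

## 5. Proof of Corollary 2

The following lemma is a form of a stability estimate of Bansil and Kitagawa [4].

**Lemma 11.** For any probability density $\rho$ and any $\psi,\psi^*\in\mathbb R^N$,
$$\rho\{T_\psi\ne T_{\psi^*}\}\le N\,\|G^\rho(\psi)-G^\rho(\psi^*)\|_+ .$$

*Proof.* Number the sites so that $\psi_i-\psi_i^*$ is nondecreasing. For almost every $x$, the maximizing indices $i(x)$ for $\psi$ and $j(x)$ for $\psi^*$ are unique.

If they differ, adding the two strict inequalities gives $\psi_i-\psi_i^*<\psi_j-\psi_j^*$. Thus $i(x)\le j(x)$ almost everywhere. For each $k$,
$$\rho\{i(x)\le k<j(x)\}=\sum_{l\le k}\big(G^\rho_l(\psi)-G^\rho_l(\psi^*)\big)\le\|G^\rho(\psi)-G^\rho(\psi^*)\|_+ .$$
Summing over $k$ proves the lemma. ∎

*Proof of Corollary 2.* Take the upper semicontinuous version of $\rho$, and let $x_0$ be a maximum point. Put $\varepsilon'=\varepsilon/(2N)$ and $\gamma=2^{-d}\varepsilon'$, and define
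$$\Omega=\{\rho\ge\gamma^2\rho(x_0)\}.$$
For $x\notin\Omega$, log-concavity gives
$$\rho\Big(\frac{x+x_0}2\Big)\ge\sqrt{\rho(x)\rho(x_0)}\ge\frac{\rho(x)}\gamma .$$
Integrating shows that $\rho(\mathbb R^d\setminus\Omega)\le2^d\gamma=\varepsilon'$.

The set $\Omega$ is a convex body. Let $\sigma$ be $\rho$ conditioned on $\Omega$. Then $\inf_\Omega\sigma\ge\gamma^2\sup\sigma\ge\gamma^2/|\Omega|$.

By John's theorem, an affine image of $\Omega$ lies between the centered balls of radii $1$ and $d$. So $\Omega$ contains a parallelepiped of volume at least $d^{-3d/2}|\Omega|$. Hence (H) holds with $\log(1/\beta)=O(d\log(dN/\varepsilon))$. This choice of $\Omega$ and $Q$ depends only on $\rho$ and $\varepsilon'$.

Apply Theorem 1 with accuracy $\varepsilon'$. The total variation distance between $\rho$ and $\sigma$ is at most $\varepsilon'$, so $\|\nu-G^\rho(\psi)\|_+\le2\varepsilon'$. Lemma 11 completes the proof. ∎

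## 6. Proof of Theorem 3

Let $\sigma$ be the uniform probability density on $\Omega$. Hypothesis (H) holds with $Q=[-1,1]^d$ and $\beta=R^{-d}$. We first bound the cost of the algorithm for $\sigma$, and then reduce $\rho$ to $\sigma$.

### 6.1. The uniform source

**Diagrams.** The weights $\psi^\circ$ are computed in time $O(N\log N)$, by sorting each coordinate and taking prefix sums.

The cells are projections of faces of the polyhedron
$$P_\psi=\{(x,r):x\in\Omega,\ r\ge x\cdot y_i-\psi_i\ \text{ for all }i\in A\}.$$
This is an intersection of $O(N)$ half-spaces in $\mathbb R^{d+1}$, which we may truncate from above. By [7], its faces can be computed and triangulated in time $O(N\log N+N^{\lceil d/2\rceil})$. This yields $G^\sigma$, $G^\rho$ and $J$ within the same bound. The matrix $J$ has $O(N^{\lceil d/2\rceil})$ nonzero entries.

**Legendre transforms.** Computing (3) means maximizing $N$ linear functions over $P_\psi$. For $d=2$, each query takes time $O(\log N)$ after near-linear preprocessing [8]. For $d\ge3$, each takes time $O(N)$ by linear programming in fixed dimension [13], and $N^2\le N^{\lceil d/2\rceil}$.

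**Linear systems.** We use the theorem of Spielman and Teng [17]. Let $\mathcal L$ be a graph Laplacian with $n$ nonzero entries, and let $b=\mathcal Lh$. Write $\|v\|_{\mathcal L}^2=v\cdot\mathcal Lv$. Given $\mathcal L$ and $b$, their algorithm finds $\tilde h$ with $\|\tilde h-h\|_{\mathcal L}\le\varepsilon_1\|h\|_{\mathcal L}$ in expected time $n\log^{O(1)}n\,\log(1/\varepsilon_1)$.

Let $\lambda_2$ and $\lambda_{\max}$ be the smallest and largest nonzero eigenvalues of $\mathcal L$. The guarantee implies
$$\|\mathcal L\tilde h-b\|_2\le\varepsilon_1(\lambda_{\max}/\lambda_2)^{1/2}\|b\|_2 .$$
We bound this ratio for $\mathcal L=-J$. The case $|A|=1$ is trivial. Since $|\Omega|\ge2^d$, we have $w_{ij}\le R^{d-1}$, so $\lambda_{\max}\le2NR^{d-1}$.

For the lower bound we use the isoperimetric inequality in a convex body [11]. For a polyhedral set $U\subset\Omega$,
$$\mathcal H^{d-1}(\partial U\cap\operatorname{int}\Omega)\ge\frac{\min(|U|,|\Omega\setminus U|)}{\operatorname{diam}\Omega}.$$
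Every active cell has mass at least $\omega$. Hence every cut of the weighted graph has weight at least $\omega/(2R\Delta)$. The edges of weight at least $w_0=\omega/(2R\Delta N^2)$ therefore connect $A$.

A unit vector with sum zero has two entries that differ by at least $N^{-1/2}$. Cauchy–Schwarz along a path of such edges gives $\lambda_2\ge w_0/N^2$.

Our right-hand sides have norm at most $1$. So the required residual $\omega/2$ is reached with $\log(1/\varepsilon_1)=O(\log(NR\Delta/\omega))$. The residual can be checked, and the solver repeated if necessary.

When the algorithm is run with accuracy $\zeta$, we have $\log(1/\omega)=O(\log(NR/\zeta))$. Thus, for any target, Theorem 1 for $\sigma$ runs in expected time
$$N^{\lceil d/2\rceil}\log^{O(1)}(NR\Delta/\zeta).\tag{7}$$

### 6.2. A density bounded above and below

We use the uniform problem as a nonlinear preconditioner. This is Bregman gradient descent under relative smoothness [5, 12]. We give the full argument because our inner solves are inexact.

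Put $c=1/(\kappa\lambda|\Omega|)$. Then
$$\sigma/\kappa\le c\rho\le\sigma,\qquad \rho\le\kappa\sigma.\tag{8}$$
Start from $\psi^0=\psi^\circ$. Given $\psi^k$, define
$$\nu^k=G^\sigma(\psi^k)+c\big(\nu-G^\rho(\psi^k)\big).$$
By (8), $\nu^k\ge c\nu$, so $\nu^k$ is a positive probability vector. Let $\psi^{k+1}$ be the output of the algorithm for source $\sigma$, target $\nu^k$ and accuracy $\zeta$.

The weights $\psi^k$ and $\psi^*$ have all cells nonempty. For any such weights $\psi$, a point $x\in C_i(\psi)$ gives
$$\psi_i-\psi_j\le x\cdot(y_i-y_j)\le R\Delta.\tag{9}$$

For $\mu\in\{\sigma,\rho\}$, define
$$\begin{aligned}D_\mu(\varphi,\psi)&=\int(u_\varphi-u_\psi)\,d\mu+G^\mu(\psi)\cdot(\varphi-\psi)\\&=\sum_i\int_{C_i(\psi)}\big(u_\varphi(x)-x\cdot y_i+\varphi_i\big)\,d\mu(x).\end{aligned}\tag{10}$$
The last integrand is nonnegative and does not depend on $\mu$. So (8) gives
$$0\le D_\sigma/\kappa\le cD_\rho\le D_\sigma.\tag{11}$$

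**Contraction.** Write $\psi=\psi^k$, $\varphi=\psi^{k+1}$ and $\xi=G^\sigma(\varphi)-\nu^k$. Expanding the first line of (10), and using $G^\rho(\psi^*)=\nu$, gives
$$D_\sigma(\psi^*,\varphi)+D_\sigma(\varphi,\psi)-D_\sigma(\psi^*,\psi)=\big(G^\sigma(\varphi)-G^\sigma(\psi)\big)\cdot(\psi^*-\varphi),$$
$$D_\rho(\varphi,\psi)-D_\rho(\psi^*,\psi)-D_\rho(\varphi,\psi^*)=\big(\nu-G^\rho(\psi)\big)\cdot(\psi^*-\varphi).$$
We also have $G^\sigma(\varphi)-G^\sigma(\psi)=c(\nu-G^\rho(\psi))+\xi$. Combining these three identities,
$$D_\sigma(\psi^*,\varphi)=(D_\sigma-cD_\rho)(\psi^*,\psi)-(D_\sigma-cD_\rho)(\varphi,\psi)-cD_\rho(\varphi,\psi^*)+\xi\cdot(\psi^*-\varphi).$$

The vector $\xi$ has sum zero and $\|\xi\|_+\le\zeta$. By (9), the last term is at most $2R\Delta\zeta$. By (11), the numbers $D_k=D_\sigma(\psi^*,\psi^k)$ therefore satisfy
$$D_{k+1}\le(1-1/\kappa)D_k+2R\Delta\zeta .$$
By (9) and (10), $D_0\le2R\Delta$. Hence
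$$D_k\le2R\Delta\,(e^{-k/\kappa}+\kappa\zeta).\tag{12}$$

**From $D_k$ to the map.** Suppose $x\in C_i(\psi^k)\cap C_j(\psi^*)$ with $i\ne j$. The integrand defining $D_k$ at $x$ equals
$$|x\cdot(y_j-y_i)-\psi_j^*+\psi_i^*|.$$
For $\gamma>0$, the set where this is at most $\gamma$ is a slab of width at most $2\gamma$. Its $\sigma$-mass is at most $\gamma R^{d-1}$. A union bound over pairs and Markov's inequality give
$$\sigma\{T_{\psi^k}\ne T^*\}\le N^2R^{d-1}\gamma+D_k/\gamma .$$
Optimizing over $\gamma$ and using (8),
$$\rho\{T_{\psi^k}\ne T^*\}\le2\kappa N\sqrt{R^{d-1}D_k}.$$

Let $Z=NR\Delta\kappa/\varepsilon$. By (12), the right side is at most $\varepsilon$ for suitable $k=O(\kappa\log Z)$ and $\zeta=Z^{-O(1)}$. Multiplying the cost (7) by $k$ proves Theorem 3. ∎

## 7. Scope

The bounds are for the algorithm of Section 4. I make no claim about the line search of [10]. The running times count real arithmetic operations, and the constants have not been optimized.

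The algorithms of [1, 2] also cover sources with no lower bound on the density. For these, the method here gives a weaker result. Suppose only that $\rho\le\Lambda\sigma$, with $\sigma$ uniform on $\Omega$. Theorem 3 applies to $(1-\varepsilon)\rho+\varepsilon\sigma$ with $\kappa=\Lambda/\varepsilon$, and yields $\|\nu-G^\rho(\psi)\|_+\le2\varepsilon$. In the plane this takes time $\Lambda N/\varepsilon$ up to logarithmic factors, even if the support is disconnected. I do not know whether near-linear time with polylogarithmic dependence on $1/\varepsilon$ is possible in that generality.
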